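# Approximate matching in graph streams needs polynomially many passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapralov proved that no one-pass semi-streaming algorithm beats the ratio $1-1/e$ for bipartite matching, even under vertex arrivals. We extend this theorem to every number of passes: no $p$-pass algorithm beats $1-\max\{e^{-p},\,1/(4p^2)\}$ unless it uses $n^{1+\Omega(1/(\log\log n)^p)}$ bits. Hence a $(1-\varepsilon)$-approximation needs at least $1/(2\sqrt\varepsilon)$ passes for every constant $\varepsilon>0$. The best previous lower bound was $\Omega(\log(1/\varepsilon))$ passes, even for edge arrivals. Since $O(1/\varepsilon^2)$ passes suffice, the pass complexity for small constant $\varepsilon$ is $(1/\varepsilon)^{\Theta(1)}$. All our bounds are unconditional.

## 1. Introduction

The input is a simple bipartite graph with $n$ vertices on each side and edge set $E$. Under *edge arrivals*, the edges come in adversarial order. Under *vertex arrivals*, the left vertices come one at a time with all their edges. A lower bound for vertex arrivals also holds for edge arrivals.

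A $p$-pass algorithm reads the same stream $p$ times and keeps $s$ bits of memory. It has unlimited time and free access to a random string. *Semi-streaming* means $s=n\,\mathrm{polylog}\,n$. At the end the algorithm outputs a set $M$ of disjoint left–right pairs. We allow $M$ to contain non-edges and credit the algorithm with $|M\cap E|$.

### Previous results

**One pass.** Improving on Goel, Kapralov and Khanna [GKK12], Kapralov [K13] showed that beating $1-1/e$ under vertex arrivals needs $n^{1+\Omega(1/\log\log n)}$ bits. This ratio is optimal [KVV90]. For edge arrivals the ratio was lowered to $1/(1+\ln 2)$ in [K21]. Assadi, Jiang and Xiang lowered it to about $0.558$ [AJX26a] and then to the optimal value $1/2$ [AJX26b].

**Several passes.** A $(1-\varepsilon)$-approximation can be found in $O(1/\varepsilon^2)$ passes. See [K13] for vertex arrivals, [ALT21] for edge arrivals, and [T26] for general graphs. The known lower bounds are much smaller.

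- Assadi and Sundaresan [AS23] proved that $\Omega(\log(1/\varepsilon))$ passes are needed, even to estimate the matching size, assuming that dense Ruzsa–Szemerédi graphs exist.
- Konrad and Naidu [KN24] proved unconditionally that two passes cannot beat $8/9$.
- Liu, Naidu, Nguyen and Sundaresan [LNNS26] proved unconditionally that $p$ passes cannot beat $1-3^{-p}$ under edge arrivals. This gives $\Omega(\log(1/\varepsilon))$ passes and is, to our knowledge, the best previous bound.

### New results

Define
$$
\varepsilon_V(p)=\max\Big\{e^{-p},\ \frac1{4p^2}\Big\},\qquad
\varepsilon_E(p)=\max\Big\{\frac{e^{1-p}}2,\ \frac1{4p^2}\Big\}.
$$

**Theorem 1.** Fix an integer $p\ge1$ and $\delta>0$. There is $c>0$ such that the following holds for all large $n$. There is a distribution on vertex-arrival streams of bipartite graphs with perfect matchings on which every $p$-pass algorithm with at most $n^{1+c/(\log\log n)^p}$ bits satisfies
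$$
\Pr\big[\,|M\cap E|\ge(1-\varepsilon_V(p)+\delta)\,n\,\big]=o(1).
$$
For edge arrivals the same holds with $\varepsilon_E(p)$ in place of $\varepsilon_V(p)$.

In particular, for every constant $\varepsilon>0$, a semi-streaming $(1-\varepsilon)$-approximation needs at least $1/(2\sqrt\varepsilon)$ passes, even under vertex arrivals.

The case $p=1$ recovers the main theorems of [K13] and [AJX26b]. For every $p\ge2$, both bounds are new and strictly improve on [LNNS26]. The table lists the ratios that cannot be beaten.

| passes | previous (edge arrivals) | new (vertex arrivals) | new (edge arrivals) |
|---|---|---|---|
| 2 | $8/9\approx0.889$ | $\approx0.865$ | $\approx0.816$ |
| 3 | $26/27\approx0.963$ | $\approx0.950$ | $\approx0.932$ |
| 10 | $1-1/59049$ | $1-1/400$ | $1-1/400$ |
| $p\ge5$ | $1-3^{-p}$ | $1-1/(4p^2)$ | $1-1/(4p^2)$ |

The polynomial bound also holds for a growing number of passes.

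**Theorem 2.** Let $n$ be large and let $1\le p\le \ln\ln n/(40\ln\ln\ln n)$. There is a distribution on vertex-arrival streams on which every $p$-pass algorithm with at most $n\,e^{\sqrt{\ln n}/5}$ bits finds a $(1-1/(16p^2))$-approximate matching with probability $o(1)$.

Thus a $(1-\varepsilon)$-approximation in this space needs $\Omega(\min\{\varepsilon^{-1/2},\ \log\log n/\log\log\log n\})$ passes.

### The idea, and what is borrowed

The constructions of [KN24, LNNS26] put an entire $(p-1)$-pass instance inside each edge of a hidden induced matching. This loses a constant factor per pass.

Our main construction (Section 5) leaves the inner instances in the open and hides only the arcs that attach their sources and sinks. It is a flow network with $2p$ layers of equal width, whose sources and sinks each occupy a $1/(2p)$ fraction of a layer. Because these sets are small, the decoy arcs of each level spoil only a $1/p$ fraction of the width. A flow equal to a $1/(2p)$ fraction of one layer survives all the levels. This is a $1/(4p^2)$ fraction of all vertices.

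The supporting tools adapt known ideas.

- Section 2 analyses a form of pointer chasing [NW93], close to the communication problem in the second proof of [LNNS26]. Our version shares tables between branches and allows more general stream orders.
- Section 4 is a torus version of the nearly-orthogonal-vector construction of [FLNRRS02, GKK12, K13].
- Section 6 gives the better constants for small $p$. It applies the nesting of [KN24, AKNS24, LNNS26] to the one-pass instances of [K13, AJX26a, AJX26b].

Apart from textbook inequalities, the only result used without proof is the blueprint theorem of [AJX26b]. It is needed only for the term $e^{1-p}/2$.

## 2. A pointer-chasing lemma

Write $[t]=\{1,\dots,t\}$. Fix alphabet sizes $t_1,\dots,t_p$ and $t_{p+1}=q$, and identify $[q]$ with $\mathbb Z_q$.

A *pointer system* has finite nonempty sets of *slots* $\Sigma_0,\dots,\Sigma_p$. For each $j\ge1$ it has a *parent map* $\pi:\Sigma_j\to\Sigma_{j-1}$ whose fibres have equal size. Its *variables* are independent and uniform:

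- a slot $\sigma\in\Sigma_0$ has one variable $f(\sigma)\in[t_1]$;
- a slot $\sigma\in\Sigma_j$ with $j\ge1$ has a variable $f(\sigma,u)\in[t_{j+1}]$ for each $u\in[t_j]$.

Slots in $\Sigma_j$ and their variables have *depth* $j$. The *value* of a slot is defined by
$$
z(\sigma)=f(\sigma)\quad(\sigma\in\Sigma_0),\qquad z(\sigma)=f\big(\sigma,z(\pi\sigma)\big)\quad(\sigma\in\Sigma_j,\ j\ge1).
$$
The variable on the right is the *selected* variable of $\sigma$. For a slot of depth $j$, which variable is selected depends only on variables of depth less than $j$.

A *schedule* produces a stream made of $k$ consecutive segments. Each slot has a fixed nonempty *window*, a subset of $[k]$, which is also the window of its variables. Segment $a$ is a function of the variables whose windows contain $a$. We require that for each $j\in[p]$ there is a partition of $[k]$ into intervals, called *$j$-blocks*, such that:

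- **(S1)** The window of each slot of depth at least $j$ lies within one $j$-block.
- **(S2)** For $\sigma\in\Sigma_j$, the window of $\pi\sigma$ lies entirely after the $j$-block that contains the window of $\sigma$.

**Lemma 3.** Let a deterministic $p$-pass algorithm with $s$ bits read such a stream. Suppose it computes, from its final memory, a guess $\hat z(\sigma)$ for each $\sigma\in\Sigma_p$. Then
$$
\frac1{|\Sigma_p|}\sum_{\sigma\in\Sigma_p}\Pr[\hat z(\sigma)=z(\sigma)]\ \le\ \frac1q+\sum_{j=1}^p\sqrt{\frac{pks}{|\Sigma_j|\,t_j}}.
$$

*Proof.* Order all variables by the first segment of their windows, breaking ties arbitrarily. Let $V^-$ be the tuple of variables that precede $V$, and let $F_{<j}$ be the tuple of variables of depth less than $j$. Let $\Pi_j$ list the memory states at the ends of all segments in the first $j$ passes, with $\Pi_0$ empty.

For a variable $V$ of depth $j$, let $\Delta(V)\in[0,1]$ be the total variation distance between the uniform law and the conditional law of $V$ given $(\Pi_j,F_{<j},V^-)$. This distance is a random variable. It is zero at depth $0$.

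**Step 1: a typical variable is nearly uniform.** Let $j\ge1$. A variable $V$ of depth $j$ is uniform and independent of $(F_{<j},V^-)$. Pinsker's inequality therefore gives
$$\mathbb E\,\Delta(V)^2\le I(V;\Pi_j\mid F_{<j},V^-),$$
with information measured in bits. By the chain rule, these terms sum to at most $H(\Pi_j)\le pks$. By Cauchy–Schwarz,
$$
\frac1{|\Sigma_j|t_j}\sum_{\sigma\in\Sigma_j}\sum_{u\in[t_j]}\mathbb E\,\Delta(f(\sigma,u))\le\sqrt{\frac{pks}{|\Sigma_j|t_j}}.\tag{1}
$$

**Step 2: the distances are fixed before the parent is read.** Let $V$ be a variable of $\sigma\in\Sigma_j$, where $j\ge1$, and let $U$ be any variable of $\pi\sigma$. We claim that $\Delta(V)$ is a function of $(\Pi_{j-1},U^-)$.

Let $B$ be the $j$-block containing the window of $\sigma$. We use the following notation.

- $Y$ consists of the variables of depth at least $j$ whose windows lie in $B$.
- $Y'$ consists of the other variables of depth at least $j$.
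- $F_B$ consists of the variables of depth less than $j$ whose windows meet $B$.
- $\Pi^B$ lists the states just before and just after each segment of $B$ in the first $j$ passes.

By (S1), the segments in $B$ are functions of $(Y,F_B)$. The other segments are functions of $(Y',F_{<j})$.

Fix $F_{<j}$. The list $\Pi_j$ takes a given value exactly when, in each of the first $j$ passes, each segment maps the prescribed state before it to the prescribed state after it. The conditions for segments in $B$ restrict $Y$ to a set determined by $(\Pi^B,F_B)$. The other conditions restrict only $Y'$.

Hence, given $(\Pi_j,F_{<j})$, the tuple $Y$ is uniform on that set and independent of $Y'$. Since $V$ belongs to $Y$, the distance $\Delta(V)$ is a function of $\Pi^B$, $F_B$, and the variables of $Y$ that precede $V$.

By (S2), every variable whose window starts by the end of $B$ precedes $U$. These variables include $Y$ and $F_B$, and they determine all segments up to the end of $B$. Together with $\Pi_{j-1}$, they therefore determine $\Pi^B$. This proves the claim.

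**Step 3: selected variables are nearly uniform.** Let $\rho(\sigma)$ be the expectation of $\Delta$ at the selected variable of $\sigma$. Fix $\sigma\in\Sigma_j$ with $j\ge1$. For a variable $U$ of $\pi\sigma$, let $\chi_U$ be the indicator that $U$ is selected.

Condition on $(\Pi_{j-1},F_{<j-1},U^-)$. This fixes $\chi_U$ and, by Step 2, all the numbers $\Delta(f(\sigma,u))\in[0,1]$. The conditional law of $U$ is at distance $\Delta(U)$ from uniform. Therefore
$$
\mathbb E\Big[\chi_U\sum_u\mathbf 1_{U=u}\,\Delta(f(\sigma,u))\Big]\le\mathbb E\Big[\chi_U\Big(\Delta(U)+\frac1{t_j}\sum_u\Delta(f(\sigma,u))\Big)\Big].
$$
Summing over $U$ gives
$$\rho(\sigma)\le\rho(\pi\sigma)+\frac1{t_j}\sum_u\mathbb E\,\Delta(f(\sigma,u)).$$
Average over $\sigma\in\Sigma_j$, using (1) and the equal fibre sizes. By induction on $j$, the average of $\rho$ over $\Sigma_p$ is at most $\sum_{j=1}^p\sqrt{pks/(|\Sigma_j|t_j)}$.

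**Step 4: guessing.** Let $V$ be a variable of $\sigma\in\Sigma_p$. Conditioning on $(\Pi_p,F_{<p},V^-)$ fixes $\hat z(\sigma)$ and whether $V$ is selected. The conditional probability that $V=\hat z(\sigma)$ is at most $1/q+\Delta(V)$. Multiply by the indicator that $V$ is selected, take expectations, and sum over $V$. This gives $\Pr[\hat z(\sigma)=z(\sigma)]\le1/q+\rho(\sigma)$. ∎

## 3. From gadgets to space lower bounds

A *gadget* is a scheduled pointer system whose stream lists, once each, the edges of a bipartite graph with sides $L\times\mathbb Z_q$ and $R\times\mathbb Z_q$, where $|L|=|R|=N$. It comes with a fixed partial map $\lambda:L\times R\to\Sigma_p$ such that $\lambda(\ell,r)$ determines $\ell$.

A pair $((\ell,y),(r,y'))$ is *secret* if $\lambda(\ell,r)$ is defined and $y'-y=z(\lambda(\ell,r))$. The gadget has *gap* $\gamma$ if, for every value of the variables:

- **(G1)** The graph has a perfect matching.
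- **(G2)** The non-secret edges have a vertex cover of size at most $(1-\gamma)Nq$.

In a *vertex-arrival gadget*, the edges at each left vertex lie in one segment and are listed consecutively.

Let $A\ge p$ and $\Phi(t)=t^{A\ln\ln t}$. A *$(\gamma,A)$-family* provides, for all $t_1,\dots,t_p\ge16$ and $q\ge2$, a gadget with gap $\gamma$ such that
$$
k\le A,\qquad|\Sigma_p|\le AN,\qquad N\le A\prod_{i=1}^p\Phi(t_i),\qquad N\le A|\Sigma_j|\prod_{i>j}\Phi(t_i)\quad(j\in[p]).\tag{2}
$$

**Proposition 4.** Suppose a $(\gamma,A)$-family exists. For $n\ge16$, put $b=\lceil2A\ln\ln n\rceil+1$ and $K=\lfloor n^{1/b^p}\rfloor$, and assume $K>(5A^4)^{12}$. Then there is a distribution on streams of graphs with $n$ vertices per side, each with a perfect matching, on which every $p$-pass algorithm with $s\le nK^{1/4}$ satisfies
$$
\mathbb E\,\max\{0,\ |M\cap E|-(1-\gamma)n\}\le5A^4K^{-1/12}\,n.
$$
Vertex-arrival gadgets give vertex-arrival streams.

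*Proof.* Put $\theta=K^{-1/12}$ and $q=\lceil1/\theta\rceil\le2/\theta$. For $0\le j\le p$ put $t_j=K^{b^{p-j}}$, so that $K\le t_j\le n$. Since $A\ln\ln t_i\le(b-1)/2$,
$$
\prod_{i>j}\Phi(t_i)\le K^{(b^{p-j}-1)/2}\le\sqrt{t_j}\qquad(0\le j\le p).
$$
Take the gadget with these parameters, and let $n_0=Nq$. By (2),
$$
n_0\le\frac{2A\sqrt n}{\theta}\le2A\theta n\le n,\qquad \frac{N}{|\Sigma_j|t_j}\le\frac A{\sqrt K}=A\theta^6\quad(j\in[p]).
$$

Use $h=\lfloor n/n_0\rfloor$ independent, vertex-disjoint copies of the gadget. Segment $a$ of the stream is the concatenation of their $a$-th segments. Match the remaining vertices by fewer than $n_0$ fixed edges in the first segment. The result is a scheduled pointer system with $h|\Sigma_j|$ slots at depth $j$.

Fix the algorithm's random string. Since $n\le2hNq$ and $s\le n\theta^{-3}$,
$$
\frac{pks}{h|\Sigma_j|t_j}\le pA\cdot2q\theta^{-3}\cdot A\theta^6\le4pA^2\theta^2.
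$$
The bound in Lemma 3 is thus at most $\theta+2p^{3/2}A\theta\le3A^3\theta$.

For each slot $\sigma$ of depth $p$, at most $q$ pairs of $M$ have $\lambda(\ell,r)=\sigma$, because they share the same $\ell$. Regard their differences $y'-y$ as $q$ guesses for $z(\sigma)$, padding the list arbitrarily. Apply Lemma 3 to each of the $q$ positions in these lists. The expected number of secret pairs in $M$ is then at most
$$qh|\Sigma_p|\cdot3A^3\theta\le3A^4\theta n.$$
By (G2), $M$ contains at most $(1-\gamma)n+n_0$ other edges. The claim follows from $n_0\le2A\theta n$, after averaging over the random string. ∎

## 4. Labellings and shifts

We need many labellings of one group. Each has its own shift, which changes that labelling and almost never changes the others.

**Lemma 5.** Let $m\ge2$ and $t\ge16$ be integers, and let $\beta\in(0,1)$. There is a finite abelian group $X$ with
$$|X|\le t^{300m^5\beta^{-4}\ln\ln t}$$
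and, for each $u\in[t]$, an element $a_u\in X$, a map $g_u:X\to\mathbb Z_m$ and a set $D_u\subseteq X$ with $|D_u|\le\beta|X|$, such that:

- **(a)** $g_u(x+ca_u)=g_u(x)+c$ for all $x\in X$ and all integers $c$.
- **(b)** $g_u(x+ca_v)=g_u(x)$ whenever $v\ne u$, $x\notin D_u$ and $|c|\le m$.

By (a), each fibre of $g_u$ has size $|X|/m$.

*Proof.* Let $d=\lceil16m^2\beta^{-2}\ln t\rceil$, and choose $a_1,\dots,a_t\in\{\pm1\}^d$ independently and uniformly. For $u\ne v$, Hoeffding's inequality gives
$$\Pr\big[|\langle a_u,a_v\rangle|>\beta d/(2m)\big]\le2e^{-\beta^2d/(8m^2)}\le2t^{-2}.$$
By a union bound, we may fix vectors with $|\langle a_u,a_v\rangle|\le\beta d/(2m)$ for all $u\ne v$.

Let $X=\mathbb Z_{md}^d$. Let $\varphi_u(x)\in\{0,\dots,md-1\}$ be the residue of $\langle a_u,x\rangle$, and put $g_u(x)=\lfloor\varphi_u(x)/d\rfloor$. Property (a) follows from $\langle a_u,a_u\rangle=d$.

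Let $h=\lfloor\beta d/2\rfloor$. Let $D_u$ consist of those $x$ for which $\varphi_u(x)\bmod d$ is less than $h$ or at least $d-h$. Since $\varphi_u$ is equidistributed, $|D_u|\le\beta|X|$. In (b), adding $ca_v$ changes the inner product by an integer of absolute value at most $h$, so $g_u$ does not change.

Finally, put $w=17m^2\beta^{-2}$. Then $d\le w\ln t$ and $\ln\ln t\ge1$, so $\ln|X|=d\ln(md)\le mw^2\ln t\,\ln\ln t$. This gives the size bound. ∎

We call the indices $u\in[t]$ *colours*.

## 5. The main construction: gap $1/(4p^2)$

**Proposition 6.** For all $p\ge1$ and $\beta\in(0,1)$ there is a $(\gamma,A)$-family of vertex-arrival gadgets with
$$\gamma=\frac1{4p^2}-2p\beta,\qquad A=300(2p)^5\beta^{-4}.$$

The rest of this section proves the proposition.

### 5.1 The network

For $j\in[p]$ put $m_j=2(p-j+1)$. Thus $m_1=2p$, $m_p=2$ and $m_{j+1}=m_j-2$. Let $X_j$ be the group given by Lemma 5 for $(m_j,t_j,\beta)$. We use the same letters $a_u,g_u,D_u$ for every $j$. Put
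$$
\Sigma_j=X_1\times\dots\times X_j,\qquad W_j=X_j\times\dots\times X_p\times\mathbb Z_q.
$$
The set $\Sigma_0$ contains only the empty tuple $\varnothing$. The parent map deletes the last coordinate.

For $u\in[t_j]$ define
$$
S_j(u)=\{(x_j,\dots,x_p,y)\in W_j:g_u(x_j)=0\},\qquad T_j(u)=\{(x_j,\dots,x_p,y)\in W_j:g_u(x_j)=1\}.
$$
Both sets have size $|W_j|/m_j$.

For each $j<p$, fix a partition of $W_{j+1}$ into $m_{j+1}$ equal parts $Q_c$, indexed by $c\in\{2,\dots,m_j-1\}$. For every such $c$ and every $v\in[t_{j+1}]$, fix bijections $Q_c\to S_{j+1}(v)$ and $T_{j+1}(v)\to Q_c$.

The network has $2p$ layers, each a copy of $W_1$:
$$
\mathrm{In}_1\to\mathrm{In}_2\to\dots\to\mathrm{In}_p\to\mathrm{Out}_p\to\dots\to\mathrm{Out}_2\to\mathrm{Out}_1.
$$
Its arcs are coloured, and parallel arcs are allowed.

**Arcs of level $j<p$.** Take $\sigma\in\Sigma_{j-1}$, $x\in X_j$ and $u\in[t_j]$ with $c:=g_u(x)\in\{2,\dots,m_j-1\}$. Let $v=f((\sigma,x),u)$. Using the fixed bijections, add two matchings of colour $u$:

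- *entry arcs* from $\{(\sigma,x-ca_u)\}\times Q_c$ in $\mathrm{In}_j$ onto $\{(\sigma,x)\}\times S_{j+1}(v)$ in $\mathrm{In}_{j+1}$;
- *exit arcs* from $\{(\sigma,x)\}\times T_{j+1}(v)$ in $\mathrm{Out}_{j+1}$ onto $\{(\sigma,x-(c-1)a_u)\}\times Q_c$ in $\mathrm{Out}_j$.

**Arcs of level $p$.** Take $\sigma\in\Sigma_{p-1}$, $x\in X_p$ and $u\in[t_p]$ with $g_u(x)=0$. For every $y\in\mathbb Z_q$, add a *middle arc* of colour $u$ from $\mathrm{In}_p$ to $\mathrm{Out}_p$:
$$
(\sigma,x,y)\ \longrightarrow\ \big(\sigma,\ x+a_u,\ y+f((\sigma,x),u)\big).
$$
Call this arc *selected* if $u=z(\sigma)$.

Arcs of level $j$ preserve the first $j-1$ coordinates and depend only on variables of depth $j$. The sources and sinks are
$$S=S_1(z(\varnothing))\subseteq\mathrm{In}_1,\qquad T=T_1(z(\varnothing))\subseteq\mathrm{Out}_1.$$

### 5.2 All sources can be routed

**Lemma 7.** Let $j\in[p]$, $\sigma\in\Sigma_{j-1}$ and $u\in[t_j]$. There are vertex-disjoint paths that join all of $\{\sigma\}\times S_j(u)$ in $\mathrm{In}_j$ to all of $\{\sigma\}\times T_j(u)$ in $\mathrm{Out}_j$.

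*Proof.* We use downward induction on $j$. For $j=p$, take the middle arcs with prefix $\sigma$ and colour $u$.

Let $j<p$. Put $X'=\{x\in X_j:g_u(x)\notin\{0,1\}\}$ and $v_x=f((\sigma,x),u)$. The entry arcs with prefix $\sigma$ and colour $u$ form a bijection
$$
\{\sigma\}\times S_j(u)\ \longrightarrow\ \bigcup_{x\in X'}\{(\sigma,x)\}\times S_{j+1}(v_x).
$$
Indeed, a vertex $(\sigma,x',w)$ with $g_u(x')=0$ and $w\in Q_c$ is the tail of exactly one such arc, the one defined by $x=x'+ca_u$. Each vertex on the right is the head of exactly one.

In the same way, the exit arcs with prefix $\sigma$ and colour $u$ form a bijection from $\bigcup_{x\in X'}\{(\sigma,x)\}\times T_{j+1}(v_x)$ onto $\{\sigma\}\times T_j(u)$.

For each $x\in X'$, insert the paths given by induction for the prefix $(\sigma,x)$ and the colour $v_x$. These paths keep the prefix $(\sigma,x)$, so paths for different $x$ are disjoint. ∎

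### 5.3 Paths must follow the pointers

Call a vertex $(x_1,\dots,x_p,y)$ of any layer *bad* if $x_j\in D_{z(x_1,\dots,x_{j-1})}$ for some $j\in[p]$. For each fixed prefix $(x_1,\dots,x_{j-1})$, at most a $\beta$ fraction of the $x_j$ satisfy this. So at most a $p\beta$ fraction of the vertices are bad.

**Lemma 8.** Every path from $S$ to $T$ with no bad vertex uses a selected middle arc.

*Proof.* The path meets each layer once. Its vertices in $\mathrm{In}_j$ and $\mathrm{Out}_j$ have a common prefix $\sigma\in\Sigma_{j-1}$, because the arcs between them have level at least $j$. We show by induction on $j$ that these vertices lie in $\{\sigma\}\times S_j(z(\sigma))$ and $\{\sigma\}\times T_j(z(\sigma))$ respectively. For $j=1$ this is the definition of $S$ and $T$.

Assume the statement for some $j<p$, and put $u=z(\sigma)$. The $j$-th coordinate of the path has $g_u$-label $0$ in $\mathrm{In}_j$ and label $1$ in $\mathrm{Out}_j$. From $\mathrm{In}_{j+1}$ to $\mathrm{Out}_{j+1}$ it has a constant value $x$. Consider the path's entry and exit arcs of level $j$.

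- If the entry arc has a colour other than $u$, then $g_u(x)=0$, by Lemma 5(b) applied at its tail.
- If the exit arc has a colour other than $u$, then $g_u(x)=1$, by Lemma 5(b) applied at its head.
- If either arc has colour $u$, then $g_u(x)\notin\{0,1\}$, by construction.

These three statements are compatible only if both arcs have colour $u$. The vertices in $\mathrm{In}_{j+1}$ and $\mathrm{Out}_{j+1}$ then lie in $\{(\sigma,x)\}\times S_{j+1}(v)$ and $\{(\sigma,x)\}\times T_{j+1}(v)$, where $v=f((\sigma,x),u)=z(\sigma,x)$. This completes the induction.

At $j=p$, the middle arc changes the $g_{z(\sigma)}$-label from $0$ to $1$. By Lemma 5(b), its colour is $z(\sigma)$. ∎

### 5.4 The bipartite graph

We use the standard reduction from disjoint paths to matching. Let $\mathcal V$ be the vertex set of the network. Each $v\in\mathcal V$ has a left copy $v^L$ and a right copy $v^R$. The edges, with duplicates merged, are:

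1. $v^Lw^R$ for each arc $v\to w$;
2. $v^Lv^R$ for each $v\notin T$;
3. a perfect matching from $T^L$ to $S^R$, chosen as a function of $z(\varnothing)$.

Each side has $|\mathcal V|=Nq$ vertices, where $N=2p|\Sigma_p|$. Moreover,
$$|T|=\frac{|W_1|}{2p}=\frac{|\mathcal V|}{4p^2}.$$

An element of $L$ or $R$ is a layer together with a tuple in $\Sigma_p$. When $\ell$ is in $\mathrm{In}_p$ and $r$ is in $\mathrm{Out}_p$, let $\lambda(\ell,r)$ be the tuple of $\ell$. A selected middle arc from $(\sigma,x,y)$ shifts $y$ by $z(\sigma,x)$, so it gives a secret edge.

**Schedule.** There are $k=p+1$ segments. For $0\le j\le p$, segment $p+1-j$ presents the left copies of $\mathrm{In}_j$ and $\mathrm{Out}_{j+1}$, where these layers exist, with all their edges. It depends only on variables of depth $j$. Give every slot of depth $j$ the window $\{p+1-j\}$, and let all blocks be singletons. Then (S1) and (S2) hold, and we have a vertex-arrival gadget.

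**Property (G1).** Lemma 7 with $j=1$ gives disjoint paths from all of $S$ to all of $T$. Take the edges of their arcs, the edges of type 3, and $v^Lv^R$ for every $v$ on none of the paths. This is a perfect matching.

**Property (G2).** Let $\mathcal B$ be the set of bad vertices. Let $\mathcal U$ consist of $S$ and all vertices reachable from $S$ by paths with no bad vertex and no selected middle arc. By Lemma 8, $\mathcal U\cap T=\emptyset$. Put
$$
C=\mathcal U^R\ \cup\ \big(\mathcal V\setminus(\mathcal U\cup T)\big)^L\ \cup\ \mathcal B^L\ \cup\ \mathcal B^R.
$$
This set covers all edges of types 2 and 3, and all edges from arcs with a bad endpoint.

Now let $v\to w$ be an arc with no bad endpoint that is not a selected middle arc. If $v\in\mathcal U$, then $w\in\mathcal U$, so $w^R\in C$. Otherwise $v^L\in C$, because no arc leaves $T$. Hence $C$ covers all non-secret edges, and
$$
|C|\le|\mathcal V|-|T|+2|\mathcal B|\le\Big(1-\frac1{4p^2}+2p\beta\Big)Nq.
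$$

**Sizes.** We have $N=2p|\Sigma_j|\prod_{i>j}|X_i|$ for $0\le j\le p$, and $|X_i|\le\Phi(t_i)$ by Lemma 5. So (2) holds. This proves Proposition 6. ∎

## 6. Better constants for few passes

### 6.1 Templates and nesting

A *template* with $P$ phases and $t$ colours has sides $L,R$ of equal size and a fixed map $\mathrm{ph}:L\times R\to[P]$. For every $i\in[P]$, $u\in[t]$ and $J_{<i}\in[t]^{i-1}$, it specifies a set $E_{i,u}(J_{<i})\subseteq\mathrm{ph}^{-1}(i)$ of edges of colour $u$.

For $J\in[t]^P$, let $G(J)$ be the coloured multigraph formed by these sets. An edge of phase $i$ is *special* if its colour is $J_i$.

We call this a *$(\gamma,\beta)$-template*, where $\gamma\in[0,1]$, if for every $J$:

- $G(J)$ has a perfect matching;
- some set $C(J)$ of at most $(1-\gamma+\beta)|L|$ vertices covers all non-special edges.

The template is *tight* if $C(J)$ also leaves at most $\gamma|L|$ edges uncovered. It is a *vertex-arrival template* if $\mathrm{ph}(\ell,r)$ depends only on $\ell$.

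A *template family* gives such a template for each $t\ge16$, with $P$ fixed and $|L|\le t^{O(\ln\ln t)}$.

**Proposition 9.** For each $j\in[p]$, suppose we have a family of $(\gamma_j,\beta)$-templates, tight if $j<p$. Then there is a $(\gamma_1\cdots\gamma_p-p\beta,\,A)$-family of gadgets for some $A$. If all the templates are vertex-arrival templates, the gadgets are vertex-arrival gadgets.

*Proof.* Use the $j$-th template with $t_j$ colours. Denote its sides by $L_j,R_j$, its number of phases by $P_j$, and its phase map by $\mathrm{ph}_j$. Put $P_{p+1}=1$.

**Slots.** An *address* of length $j$ is a tuple $\alpha=(i_1,\ell_1,\dots,i_j,\ell_j)$ with $i_a\in[P_a]$ and $\ell_a\in L_a$. Let $\Sigma_j$ consist of the pairs $(\alpha,i)$ with $\alpha$ of length $j$ and $i\in[P_{j+1}]$. The parent of $((\alpha,i,\ell),i')$ is $(\alpha,i)$. Write $z(\alpha)$ for the vector $(z(\alpha,i))_i$.

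**Graph.** For $\alpha$ of length $j-1$ and $J\in[t_j]^{P_j}$, we define a graph $G_j(\alpha,J)$ with sides
$$L_j\times\dots\times L_p\times\mathbb Z_q\qquad\text{and}\qquad R_j\times\dots\times R_p\times\mathbb Z_q.$$
The graph $G_{p+1}(\alpha,J)$ is the matching $y\mapsto y+J$ on $\mathbb Z_q$. For $j\le p$, take each edge $(\ell,r)\in E_{i,u}(J_{<i})$ of the $j$-th template, and put
$$\alpha'=(\alpha,i,\ell),\qquad J'=\big(f((\alpha',i'),u)\big)_{i'\in[P_{j+1}]}.$$
Place a copy of $G_{j+1}(\alpha',J')$ between the left vertices that begin with $\ell$ and the right vertices that begin with $r$.

The gadget's graph is $G_1(\varnothing,z(\varnothing))$, with duplicates merged. By downward induction every $G_j(\alpha,J)$ has a perfect matching, so (G1) holds.

For $\ell=(\ell_1,\dots,\ell_p)$ and $r=(r_1,\dots,r_p)$, put $i_j=\mathrm{ph}_j(\ell_j,r_j)$ and
$$\lambda(\ell,r)=((i_1,\ell_1,\dots,i_p,\ell_p),1).$$

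**Schedule.** Index the segments by $\prod_{j\le p}[P_j+1]$ in lexicographic order. Put each edge in the segment $(i_1,\dots,i_p)$ given by its phases, so that segments with some $i_j=P_j+1$ are empty. For vertex-arrival templates, the left endpoint determines the segment.

Let $(\alpha,i)$ be a slot whose address has phases $i_1,\dots,i_j$.

- If $j<p$, its window consists of the segments that begin with $(i_1,\dots,i_j)$ and whose next entry exceeds $i$.
- If $j=p$, its window is the single segment $(i_1,\dots,i_p)$.

Phase $i$ of a template depends only on $J_{<i}$, so each variable affects only segments in its window. Let the $j$-blocks be the sets of segments with a common prefix of length $j$. Then (S1) and (S2) hold.

**Cover.** An edge of $G_j(\alpha,\cdot)$ extends $\alpha$, through its phases and left coordinates, to an address $\alpha^*$ of length $p$. Call the edge secret if it shifts the $\mathbb Z_q$-coordinate by $z(\alpha^*,1)$. For $j=1$ this agrees with Section 3.

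We claim that the non-secret edges of $G_j(\alpha,z(\alpha))$ have a cover whose size, relative to one side, is at most
$$c_j:=1-\gamma_j\cdots\gamma_p+(p+1-j)\beta.$$
For $j=p+1$ all edges are secret, and $c_{p+1}=0$.

For $j\le p$, first take all vertices that begin with an element of $C(z(\alpha))$. Every uncovered template edge is special, so its colour is $z(\alpha,i)$ and the copy placed on it is $G_{j+1}(\alpha',z(\alpha'))$. Add the inductive cover of each such copy. For $j=p$ these added covers are empty. For $j<p$ there are at most $\gamma_j|L_j|$ of them, by tightness. In both cases the relative size is at most
$$1-\gamma_j+\beta+\gamma_jc_{j+1}\le c_j.$$
The case $j=1$ is (G2).

**Sizes.** We have $N=\prod_j|L_j|$, $|\Sigma_j|\ge\prod_{i\le j}|L_i|$, $|\Sigma_p|=N\prod_jP_j$ and $k=\prod_{j\le p}(P_j+1)$. So (2) holds for a large enough constant $A$. ∎

### 6.2 A tight vertex-arrival template

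The following is a version of the construction in [K13].

**Lemma 10.** For all $m\ge2$ and $\beta\in(0,1)$ there is a family of tight vertex-arrival $(\gamma,\beta)$-templates with $\gamma=(1-1/m)^m$.

*Proof.* Take $X$ from Lemma 5 for $(m,t,\beta)$, and use $m+1$ phases. For $i\in[m+1]$ let
$$U_i=\{x\in X^m:\ g_{J_l}(x_l)\ne0\text{ for all }l<i\}.$$
This set depends only on $J_{<i}$, and its size is $(1-1/m)^{i-1}|X|^m$.

Let $R=X^m\times\{0,\dots,m-1\}$ and $R^*=U_{m+1}\times\{0,\dots,m-1\}$, so that $|R^*|=\gamma|R|$. The left side is a disjoint union of fixed sets $L^1,\dots,L^{m+1}$, with $|L^i|=|U_i|$ for $i\le m$ and $|L^{m+1}|=|R^*|$. Since $\sum_{i\le m}|U_i|=(1-\gamma)|R|$, we have $|L|=|R|$. A pair with left endpoint in $L^i$ has phase $i$.

For $i\le m$, identify $L^i$ with $U_i$ by a bijection that depends only on $J_{<i}$. In colour $u$, join $x\in L^i$ to $(x',c)$ for each $c\in\{0,\dots,m-1\}$, where $x'$ is $x$ with $ca_u$ added to coordinate $i$. In phase $m+1$, every colour consists of the same perfect matching from $L^{m+1}$ to $R^*$.

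For $x\in L^i$ with $i\le m$, take the special edge with $c\equiv-g_{J_i}(x_i)\pmod m$. These edges match $L^i$ bijectively to $(U_i\setminus U_{i+1})\times\{0,\dots,m-1\}$. With the last phase they form a perfect matching.

Let $C(J)$ consist of $R^*$ and, for each $i\le m$, those $x\in L^i$ with $x\notin U_{m+1}$ or $x_i\in D_{J_i}$. Its size is at most
$$\gamma|R|+(1-2\gamma)|R|+\beta|R|=(1-\gamma+\beta)|R|.$$

An uncovered edge has phase $i\le m$ and satisfies $x\in U_{m+1}$, $x_i\notin D_{J_i}$ and $x'\notin U_{m+1}$. Hence $g_{J_i}(x_i+ca_u)=0\ne g_{J_i}(x_i)$. By Lemma 5, this forces $u=J_i$ and determines $c$. So all uncovered edges are special, and there are at most $m|U_{m+1}|=\gamma|L|$ of them. ∎

### 6.3 An edge-arrival template

A *proper blueprint* is a matching $\mathcal E=\mathcal E_1\sqcup\dots\sqcup\mathcal E_P$ between two copies of $\mathbb Z_m^P$ with the following *ban property*. For every $(\xi,\xi')\in\mathcal E_i$ and every $w\in\mathbb Z_m^{P-i+1}$, at least one of the left vertex $(\xi_{<i},w)$ and the right vertex $(\xi'_{<i},w)$ is unmatched. The *value* of the blueprint is $\nu=|\mathcal E|/m^P$.

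**Blueprint theorem** ([AJX26b, Theorem 3]). There are proper blueprints whose values tend to $2/3$.

The next lemma recasts the blueprint reduction of [AJX26a] as a template.

**Lemma 11.** A proper blueprint of value $\nu>0$ gives, for every $\beta\in(0,1)$, a family of $(\nu/(2-\nu),\beta)$-templates.

*Proof.* Every $(\xi,\xi')\in\mathcal E_i$ has $\xi_{\ge i}\ne\xi'_{\ge i}$, since otherwise $w=\xi_{\ge i}$ violates the ban property. In particular $m\ge2$.

Take $X$ from Lemma 5 for $(m,t,\beta/P^2)$. Let $\Omega$ be the set of triangular arrays $x=(x_{i,l})_{1\le i\le l\le P}$ with entries in $X$. Define the label $\kappa(x)\in\mathbb Z_m^P$ by
$$\kappa_l(x)=\sum_{i\le l}g_{J_i}(x_{i,l}).$$
All label classes have equal size, and $\kappa_{<i}$ depends only on $J_{<i}$. Each side of the template is a copy of $\Omega$ together with $(1-\nu)|\Omega|$ extra vertices.

For $(\xi,\xi')\in\mathcal E_i$, let $d=\xi'-\xi$, with entries represented in $\{0,\dots,m-1\}$. In phase $i$ and colour $u$, join each left array $x$ with $\kappa_{<i}(x)=\xi_{<i}$ to the right array $x'$ obtained as follows:

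- add $d_la_{J_l}$ to $x_{l,l}$ for each $l<i$;
- add $d_la_u$ to $x_{i,l}$ for each $l\ge i$.

In phase $P+1$, in every colour, match the extra vertices of each side bijectively to the arrays on the other side whose labels are unmatched in $\mathcal E$.

Since $d_{\ge i}\ne0$, row $i$ is the last row in which $x$ and $x'$ differ. So the endpoints of an edge determine its phase, independently of $J$. This defines $\mathrm{ph}$, which we extend arbitrarily to the remaining pairs.

If $u=J_i$, the translation $x\mapsto x'$ maps the label class $\xi$ bijectively onto the class $\xi'$. These edges and the last phase form a perfect matching.

If $u\ne J_i$ and no $x_{i,l}$ lies in $D_{J_i}$, then $\kappa(x)=(\xi_{<i},w)$ and $\kappa(x')=(\xi'_{<i},w)$ for the same $w$. One of these labels is unmatched, by the ban property.

Thus the non-special edges are covered by the arrays with unmatched labels, together with the left arrays that have some $x_{i,l}\in D_{J_i}$. This cover has size at most $(2-2\nu+\beta)|\Omega|$, while each side has size $(2-\nu)|\Omega|$. ∎

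## 7. Proofs of the theorems

**Proof of Theorem 1.** We have three families of gadgets.

1. Proposition 6 gives vertex-arrival families with gap arbitrarily close to $1/(4p^2)$.
2. Proposition 9, with Lemma 10 at every level, gives vertex-arrival families with gap arbitrarily close to $e^{-p}$.
3. Proposition 9, with Lemma 10 at the levels $j<p$ and Lemma 11 at level $p$, gives families with gap arbitrarily close to $e^{1-p}/2$. Here we use $\nu/(2-\nu)\to1/2$ as $\nu\to2/3$.

Choose a $(\gamma,A)$-family with $\gamma\ge\varepsilon_V(p)-\delta/2$ for vertex arrivals, or $\gamma\ge\varepsilon_E(p)-\delta/2$ for edge arrivals. The constant $A$ depends only on $p$ and $\delta$.

In Proposition 4 we then have $K=n^{\Omega(1/(\log\log n)^p)}$, which tends to infinity. For a small enough $c$, the algorithm's memory is at most $nK^{1/4}$. By Markov's inequality, the probability in the theorem is at most $10A^4K^{-1/12}/\delta=o(1)$. ∎

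**Proof of Theorem 2.** Apply Proposition 6 with $\beta=1/(16p^3)$. Then $\gamma=1/(8p^2)$ and $A=O(p^{17})$.

For large $n$, the parameters of Proposition 4 satisfy $b\le(\ln\ln n)^{19}$. Hence $b^p\le\sqrt{\ln n}$ and $K\ge\lfloor e^{\sqrt{\ln n}}\rfloor$. So $K>(5A^4)^{12}$, and the algorithm's memory is at most $nK^{1/4}$.

A $(1-1/(16p^2))$-approximate matching exceeds $(1-\gamma)n$ by at least $n/(16p^2)$. By Markov's inequality, the algorithm finds one with probability at most $80p^2A^4K^{-1/12}=o(1)$. ∎

**What remains open.** For constant $\varepsilon$, the number of passes now lies between $\Omega(\varepsilon^{-1/2})$ and $O(\varepsilon^{-2})$, and we do not determine the exponent. Our bounds concern finding a matching, not estimating its size. For one pass, we do not improve the space bound $n^{1+\Omega(1/\log\log n)}$.
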